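\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\M}{\mathbb M}
\newcommand{\Z}{\mathcal Z}
\newcommand{\G}{\mathcal G}
\newcommand{\V}{\mathcal V}
\newcommand{\Sm}{\mathcal S}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\1}{\mathbf 1}
\newcommand{\sv}{\mathsf v}
\newcommand{\hk}{\mathsf p}
\newcommand{\eps}{\varepsilon}
\newcommand{\rn}{\varrho_\nu}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\Tr}{Tr}

\title{The Euclidean $\phi^4_2$ theory as a limit of a dilute Bose gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

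\begin{document}
\maketitle

\begin{abstract}
We derive the complex Euclidean $\phi^4_2$ theory from the Gibbs state of an interacting Bose gas on the two-dimensional torus, with no condition relating the range $\eps$ of the interaction to the semiclassical parameter $\nu$. Earlier derivations required $\eps\geq\nu^{1/2-c}$, which excludes dilute gases. The limiting coupling constant is renormalized when $\log\eps^{-1}$ is of order $\nu^{-1}$, and it vanishes for still shorter ranges. We also treat general repulsive potentials of short range, including hard discs, for which the coupling constant is determined by the scattering length. For the scaled potentials, we show that the Wick-ordered reduced density matrices of all orders converge uniformly if and only if $\nu(\log\nu^{-1})^2\log\eps^{-1}\to0$. The proof combines (a) the Golden--Thompson inequality with the description of the free gas as a Poisson process in a random field, (b) a Dyson-type bound that allows potentials of indefinite sign, and (c) an analysis of the two ends of the open Brownian paths in the loop representation.
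\end{abstract}

\section{Introduction}

\subsection{Overview}
The complex Euclidean $\phi^4_2$ theory is the probability measure formally proportional to
\[
\exp\Big(-\int\bar\phi\,(\kappa-\Delta/2)\phi-\frac\lambda2\int|\phi|^4\Big)\,\mathrm D\phi .
\]
Its typical fields are distributions, and it is constructed by Wick ordering the quartic term \cite{Nelson}. In physics it serves as the effective description of a weakly interacting planar Bose gas near the superfluid transition \cite{PRS}. There the gas is \emph{dilute}: the range of the potential is much shorter than the distance between particles, and the potential enters only through its scattering length.

Rigorous derivations of such measures from quantum Gibbs states were first given in one dimension \cite{LNR15,FKSS17}, and then in two and three dimensions for interactions of fixed range \cite{LNR21,FKSS22}.

\subsection{The $\phi^4_2$ theory as a limit of a dilute Bose gas}
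The local theory arises in a joint limit $\nu,\eps\to0$. The gas has of order $\nu^{-1}\log\nu^{-1}$ particles in a unit box, its thermal wavelength is $\sqrt\nu$, and its interaction has range $\eps$. Fr\"ohlich, Knowles, Schlein and Sohinger \cite{FKSS} proved convergence of the relative partition function, and uniform convergence of the Wick-ordered reduced density matrices, under the condition
\[
\eps\geq\exp\big(-(\log\nu^{-1})^{1/2-c}\big).
\]
Trapped gases are treated in \cite{CKRT}. Ranges $\eps=\nu^{\sigma}$ with small $\sigma$ were reached, in weaker topologies, by Nam, Zhu and Zhu \cite{NZZ} and by Nam, Yang and Zhu \cite{NYZ}. Jougla and Rougerie \cite{JR} obtained the free energy for $\sigma<1/24$. The widest range known to us is due to Liang \cite{Liang}, who proved convergence of the free energy and Hilbert--Schmidt convergence of the density matrices for all $\sigma<1/2$ and nonnegative potentials. In all these works each particle interacts with many others at once. The dilute regime, roughly $\sigma>1/2$, is stated as an open problem in \cite{JR}.

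In this paper we remove the condition on $\eps$. For the potentials of \cite{FKSS}, with bare coupling constant $g$, the gas is described for all $\nu,\eps\to0$ by the $\phi^4_2$ theory with coupling constant
\begin{equation}\label{lambdaA}
\lambda=\Big(\frac1g+\frac{\nu}{2\pi}\log\eps^{-1}\Big)^{-1}.
\end{equation}
Thus the limit has coupling $g$ if $\nu\log\eps^{-1}\to0$, it has a smaller positive coupling if $\nu\log\eps^{-1}$ has a positive finite limit, and it is free if $\nu\log\eps^{-1}\to\infty$. We prove the same result for general repulsive potentials of short range, such as hard discs of diameter $e^{-2\pi/(\lambda\nu)}$. Finally, we find the exact range of $\eps$ in which the uniform convergence of \cite{FKSS} holds.

\subsection{Outlook}
We work in a fixed periodic box in two dimensions. Traps, the thermodynamic limit and the dilute regime in three dimensions are not addressed. In the thermodynamic limit, the leading interaction term in the free energy of the dilute planar gas is known \cite{DMS,MS}. The field theory appears at a finer precision than those results provide.

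\section{Setup and results}

\subsection{Classical field theory}
Let $\Lambda=\mathbb R^2/\mathbb Z^2$, fix $\kappa>0$, and put $h=\kappa-\Delta/2$. Its eigenfunctions are $e_k(x)=e^{2\pi ik\cdot x}$, with eigenvalues $h_k=\kappa+2\pi^2|k|^2$, $k\in\mathbb Z^2$. Let $(X_k)$ be independent standard complex Gaussians, with law $\P$ and expectation $\E$. The free field $\phi=\sum_kh_k^{-1/2}X_ke_k$ has covariance $G(x-y)=h^{-1}(x,y)$. For $\lambda_*\geq0$ we set
\[
V=\frac12\int\wick{|\phi|^4},\qquad\zeta=\E e^{-\lambda_*V},\qquad
\gamma_p(\x,\y)=\frac1\zeta\,\E\Big[e^{-\lambda_*V}\prod_{i=1}^p\phi(x_i)\bar\phi(y_i)\Big].
\]

Given a sequence $K=(K_p)_{p\geq0}$ of symmetric kernels on $\Lambda^p\times\Lambda^p$ and a kernel $\Sigma$ on $\Lambda\times\Lambda$, define
\begin{equation}\label{T}
(T_\Sigma K)_p(\x,\y)=\sum_{\mathfrak m}\prod_{(i,j)\in\mathfrak m}\Sigma(x_i,y_j)\;K_{p-|\mathfrak m|}(\text{unmatched }x_i,\ \text{unmatched }y_j).
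\end{equation}
The sum runs over all partial matchings $\mathfrak m$ between the indices of $\x$ and those of $\y$. Then $T_\Sigma T_{\Sigma'}=T_{\Sigma+\Sigma'}$. The Wick-ordered correlation functions are $\widehat\gamma=T_{-G}\gamma$.

\subsection{Quantum many-body system}
On the bosonic Fock space over $L^2(\Lambda)$ we consider
\[
H=H^{(0)}+\bigoplus_{n\geq0}\Big(\nu\sum_{i<j}w(x_i-x_j)-\nu\alpha n+\theta\Big),\qquad H^{(0)}=\nu\,\mathrm d\Gamma(h).
\]
Put $Z=\Tr e^{-H}$ and $\Omega=e^{-H}/Z$. The reduced density matrices are
\[
\Gamma_p(\x,\y)=\Tr\big(a^*(y_1)\cdots a^*(y_p)\,a(x_1)\cdots a(x_p)\,\Omega\big).
\]
A superscript $(0)$ denotes the same objects for $H^{(0)}$. The relative partition function is $\Z=Z/Z^{(0)}$, and the Wick-ordered reduced density matrices are $\widehat\Gamma=T_{-\Gamma^{(0)}_1}\Gamma$. This agrees with the definition in \cite{FKSS}.

We write $B_r$ for the disc of radius $r$ about the origin, and consider two classes of potentials.
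\begin{itemize}
\item[(A)] Fix $g>0$ and a smooth, even, real function $v$ supported in $B_1$, with $\hat v\geq0$ and $\int v=1$. It may change sign. For $0<\eps\leq1/8$ let $v^\eps=\eps^{-2}v(\cdot/\eps)$ and $w=g\nu v^\eps$. Define $\lambda$ by \eqref{lambdaA}, and put $\sv=v^\eps$.
\item[(B)] Fix $b>0$. Let $w=w_\nu$ be any radial measurable function with values in $[0,\infty]$, supported in $B_{\nu^{1/2+b}}$ and not almost everywhere zero. Its scattering length $a$ is defined by
\begin{equation}\label{scat}
\frac{2\pi}{\log(r/a)}=\min\Big\{\int_{B_r}|\nabla f|^2+w|f|^2\;:\;f=1\text{ on }\partial B_r\Big\}
\end{equation}
for any disc $B_r\subset\mathbb R^2$ containing the support of $w$ in its interior \cite{LY}. Put $\lambda=2\pi/(\nu\log a^{-1})$, which we assume to be bounded, and let $\sv$ be the Dirac mass at $0$.
\end{itemize}
In case (B), $H$ is defined by its quadratic form, and $e^{-H}$ is zero on the orthogonal complement of the form domain.

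Write $L=\log\nu^{-1}$, and let
\[
c_k=\frac{\nu}{e^{\nu h_k}-1},\qquad G_\nu=\sum_kc_ke_k,\qquad\rn=G_\nu(0)=\frac L{2\pi}+O(1),
\]
so that $\nu\Gamma_1^{(0)}(x,y)=G_\nu(x-y)$. The counterterms are
\begin{equation}\label{counter}
\alpha=\lambda(\rn+\tau),\qquad\theta=\lambda\big(\tfrac12\rn^2+\tau\rn-E\big),\qquad
\tau=\int\sv\,G_\nu,\qquad E=\frac12\int\sv\,G_\nu^2 .
\end{equation}
In case (B) this reads $\alpha=2\lambda\rn$ and $\theta=\lambda\rn^2$.

\subsection{Results}

\begin{theorem}\label{main}
Assume (A) with $\eps=\eps(\nu)\to0$, or (B). Choose $\alpha,\theta$ as in \eqref{counter}, and suppose that $\lambda\to\lambda_*\in[0,\infty)$ as $\nu\to0$. Then
\[
\Z\to\zeta,\qquad\nu\widehat\Gamma_1\to\widehat\gamma_1\ \text{ uniformly},\qquad\nu^p\Gamma_p\to\gamma_p\ \text{ in }L^2(\Lambda^{2p})\text{ for all }p .
\]
If $w\geq0$, the last convergence holds in $L^r(\Lambda^{2p})$ for all $r<\infty$.
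\end{theorem}

Under (A) we have $0<\lambda\leq g$, so every sequence $(\nu,\eps)\to0$ has a subsequence to which the theorem applies.

\begin{theorem}\label{uniform}
In case (A) of Theorem \ref{main}, the following are equivalent.
\begin{itemize}
\item[(i)] $\nu^p\widehat\Gamma_p\to\widehat\gamma_p$ uniformly, for every $p$.
\item[(ii)] $\nu^2\widehat\Gamma_2\to\widehat\gamma_2$ uniformly.
\item[(iii)] $\nu(\log\nu^{-1})^2\log\eps^{-1}\to0$.
\end{itemize}
\end{theorem}

\begin{remark}\label{stable}
Both theorems remain true if $\alpha$ is changed by $o(\lambda/L)$ and $\theta$ by $o(1)$; see the end of Section \ref{sec:cl}. In particular, requiring $v$ to be supported in $B_1$ only normalizes $\eps$.

This also covers the Hamiltonian of \cite{FKSS} whenever $\eps\geq\sqrt\nu L^2$. That Hamiltonian has $g=1$, includes the terms $i=j$, and has counterterms \eqref{counter} with $1$ in place of $\lambda$ and with $G$ in place of $G_\nu$ in $\tau$ and $E$. In this range $1-\lambda=O(\nu L)$, and the terms $i=j$ shift $\alpha$ by $O(\nu\eps^{-2})=O(L^{-4})$. Since $\|G-G_\nu\|_2\leq C\sqrt\nu$ and $\|v^\eps\|_2\leq C/\eps$, the Cauchy--Schwarz inequality shows that $\tau$ changes by $O(L^{-2})$ and $E$ by $O(L^{-1})$. So \cite[Theorem 2.1]{FKSS} holds unchanged for $\eps\geq\sqrt\nu L^2$. For $\eps\leq\sqrt\nu$ the terms $i=j$ are no longer small, which is why we omit them and use $G_\nu$.
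\end{remark}

\section{Structure of the proof}

Throughout, $\nu$ is small. The positive constants $c,C$ may change from line to line. They depend only on $\kappa,g,v,b,p$, the bound on $\lambda$, and the constant $C_0$ below. Powers of $L$ are absorbed into $\nu^c$ without comment. We abbreviate $K_p=\nu^p\Gamma_p$, so that $\widehat K=T_{-G_\nu}K$ is the sequence $(\nu^p\widehat\Gamma_p)$.

We pass through a field theory built on the smooth Gaussian field $u=\sum_k\sqrt{c_k}X_ke_k$. With $\rho=|u|^2$, let
\[
U=\frac\lambda2\langle\rho,\sv*\rho\rangle-\alpha\int\rho+\theta,\qquad z=\E e^{-U},\qquad\mathrm d\mu=\frac1ze^{-U}\,\mathrm d\P .
\]
Let $\gamma^\nu_p$ be the correlation functions of $u$ under $\mu$, and put $\widehat\gamma^\nu=T_{-G_\nu}\gamma^\nu$. Let $\Psi_u$ be the normalized coherent state with $a(x)\Psi_u=\nu^{-1/2}u(x)\Psi_u$, and put
\[
\Omega_{\rm cl}=\int|\Psi_u\rangle\langle\Psi_u|\,\mathrm d\mu .
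\]
The reduced density matrices of $\Omega_{\rm cl}$ are $\nu^{-p}\gamma_p^\nu$. The proof has three steps.

\smallskip\noindent\textbf{Step 1.} We compare the Gibbs state with $\Omega_{\rm cl}$ in trace norm $\|\cdot\|_{\rm tr}$.

\begin{proposition}\label{step1}
Assume (A) or (B). Let $0\leq\alpha\leq C_0\lambda L$, and let $\theta$ be arbitrary. Then
\[
|\Z/z-1|+\|\Omega-\Omega_{\rm cl}\|_{\rm tr}+\|K_p-\gamma_p^\nu\|_{\rm tr}\leq C\nu^c .
\]
\end{proposition}

The hypothesis on $\alpha$ holds for \eqref{counter}, because $0\leq\hat\sv\leq C$ gives $0\leq\tau\leq C\rn$.

\smallskip\noindent\textbf{Step 2.} We take the limit of the intermediate theory.

\begin{proposition}\label{step2}
Under the assumptions of Theorem \ref{main}, $z\to\zeta$, $\widehat\gamma_p^\nu\to\widehat\gamma_p$ uniformly, and $\gamma^\nu_p\to\gamma_p$ in $L^r$ for all $r<\infty$.
\end{proposition}

\noindent\textbf{Step 3.} We study the kernels $K_p$ pointwise. Let $\Sm$ be the smoothing operation
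\[
\Sm K_p=(e^{-\nu h})^{\otimes p}K_p\,(e^{-\nu h})^{\otimes p}.
\]
In case (A), put $\eta=\nu\log\eps^{-1}$ and $t_0=e^{-L^3}$. For independent Brownian motions $\mathsf B_i$ started at $x_i$, define
\begin{equation}\label{F}
F(\x)=\mathbf E\exp\Big(-\sum_{i<j}I_{ij}\Big),\qquad I_{ij}=\int_0^{t_0}w\big(\mathsf B_i(t)-\mathsf B_j(t)\big)\,\mathrm dt .
\end{equation}

\begin{proposition}\label{step3}
Under the assumptions of Proposition \ref{step1}, the following hold.
\begin{itemize}
\item[(i)] If $w\geq0$, then $\|K_p\|_\infty\leq L^C$.
\item[(ii)] Assume (A) and $\eta L^{3/2}\to0$. There are kernels $K'_p$ such that, uniformly in $\x,\y$,
\[
K_p(\x,\y)=F(\x)F(\y)K_p'(\x,\y)+O(\nu^c),\qquad(T_{-G_\nu}K')_p=\Sm\widehat\gamma^\nu_p+O(\nu^c).
\]
\end{itemize}
\end{proposition}

The theorems are deduced in Section \ref{sec:end}.

Several ingredients come from earlier work. Step 2 adapts the Nelson bound and the Gaussian integration by parts of \cite{FKSS}. The variational method and the use of Pinsker's inequality go back to \cite{LNR15,LNR21}. A comparison by relative entropy based on upper symbols, that is, on mixtures of coherent states such as $\Omega_{\rm cl}$, is the approach of Liang \cite{Liang3,Liang}; see also \cite{DNR}. Trading kinetic energy for a softer potential is Dyson's idea \cite{Dyson}. It was combined with Neumann boxes in two dimensions in \cite{LY}, and with a momentum cutoff in \cite{LSS,DMS}. Sliding boxes come from \cite{CLY}, and potentials with a negative part were studied at zero temperature in \cite{Lee,Yin}. The main point of Step 1 is that the Golden--Thompson inequality remains sharp for potentials whose range is somewhat \emph{shorter} than $\sqrt\nu$. Such a range can be reached by Dyson's method using only momenta that are not thermally excited.

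\section{Proof of Proposition \ref{step2}}\label{sec:cl}

We have $0\leq c_k\leq h_k^{-1}$ and $c_k\to h_k^{-1}$. By the Hausdorff--Young inequality, $G_\nu\to G$ in every $L^r$, $r<\infty$. So the last claim follows from the uniform convergence, as $\gamma^\nu=T_{G_\nu}\widehat\gamma^\nu$. Expanding the Wick product and using \eqref{counter}, we find $U=\lambda(U_4+U_2)$, where
\[
U_4=\frac12\iint\sv(x-y)\,\wick{|u(x)|^2|u(y)|^2},\qquad U_2=\sum_km_kc_k(|X_k|^2-1),
\]
and $m_k=\int\sv(x)G_\nu(x)(\cos2\pi k\cdot x-1)\,\mathrm dx$. In case (B), $m_k=0$. In case (A),
\begin{equation}\label{mk}
|m_k|\leq C(\eps|k|)^{1/2}\|v^\eps\|_{8/7}\|G_\nu\|_8\leq C\eps^{1/4}|k|^{1/2}.
\end{equation}

\subsection{$L^2$-estimates}
Let $D_x=\sum_k\sqrt{c_k}\,e_k(x)\,\partial_{\bar X_k}$, and let $\bar D_x$ be its complex conjugate. Let $\mathcal D$ be a product of $j\leq4$ such operators at points $x_1,\dots,x_j$; higher derivatives of $U$ vanish. Then $\mathcal DU_4$ is a finite linear combination of terms
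\[
\sum_{k_1+\dots+k_4=0}\hat\sv(\cdot)\prod_{i\leq j}c_{k_i}e_{\pm k_i}(x_i)\prod_{i>j}\sqrt{c_{k_i}}\;\wick{\prod_{i>j}X^\#_{\pm k_i}},
\]
where $X^\#$ is $X$ or $\bar X$, and $\hat\sv$ is evaluated at a sum of two of the $k_i$. Bound $\hat\sv$ by $C$ and $c_k$ by $h_k^{-1}$. By Wick's theorem, the squared $L^2(\P)$-norm of such a term is at most
\[
C\sum_k\widehat{G^j}(k)^2\,\widehat{G^{4-j}}(k)\leq C\|G^j\|_2^2\,\|G^{4-j}\|_1<\infty .
\]
Since $\hat\sv(k)\to1$ for each $k$, dominated convergence in these sums shows that $\mathcal DU_4$ is bounded and converges in $L^2(\P)$, uniformly in $x_1,\dots,x_j$. For $j=0$ the limit is $V$. By \eqref{mk},
\[
\|\mathcal DU_2\|_{L^2(\P)}\leq C\Big(\sum_km_k^2h_k^{-2}\Big)^{1/2}+C\sum_k|m_k|h_k^{-2}\to0 .
\]
For Gaussian polynomials $Y$ of degree at most four, hypercontractivity gives $\|Y\|_q\leq Cq^2\|Y\|_2$ for $q\geq2$. Hence these limits hold in every $L^q(\P)$.

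\subsection{Integrability of $e^{-U}$}
A subscript $N\geq2$ denotes restriction of $u$ to the modes $|k|\leq N$. As above,
\[
\|U_4-U_{4,N}\|_2^2\leq C\sum_{|k|>N}h_k^{-1}\widehat{G^3}(k)\leq C/N .
\]
The covariance $G_{\nu,N}$ of $u_N$ is bounded in absolute value by $\varrho=G_{\nu,N}(0)\leq C\log N$. Using $\hat\sv\geq0$ and $\hat\sv(0)=1$, we get
\begin{align*}
U_{4,N}&=\tfrac12\langle\rho_N-\varrho,\sv*(\rho_N-\varrho)\rangle-\iint(\sv G_{\nu,N})(x-y)\,\bar u_N(x)u_N(y)+\tfrac12\int\sv\,G_{\nu,N}^2\\
&\geq\tfrac12\Big(\int\rho_N-\varrho\Big)^2-C\varrho\int\rho_N-C\varrho^2\geq-C\log^2N .
\end{align*}
Hypercontractivity and Markov's inequality give $\P(U_4<-C\log^2N-1)\leq C\exp(-cN^{1/4})$. So $\E e^{-qU_4}$ is bounded for every $q\geq0$. So is $\E e^{-qU_2}=\prod_ke^{qm_kc_k}(1+qm_kc_k)^{-1}$ for small $\nu$, because $\sum_km_k^2c_k^2\to0$. It follows that $e^{-U}\to e^{-\lambda_*V}$ in every $L^q(\P)$, and in particular $z\to\zeta$.

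\subsection{Convergence of correlation functions}
Repeated Gaussian integration by parts gives
\[
\widehat\gamma_p^\nu(\x,\y)=\frac1z\,\E\big[D_{x_1}\cdots D_{x_p}\bar D_{y_1}\cdots\bar D_{y_p}e^{-U}\big].
\]
By the Leibniz rule, the integrand is $e^{-U}$ times a polynomial in the derivatives $\mathcal DU$. By H\"older's inequality, $\widehat\gamma^\nu_p$ converges uniformly. Testing against Fourier modes identifies the limit as $\widehat\gamma_p$. \qed

\smallskip
The changes allowed in Remark \ref{stable} add the same $o(1)$ to every $m_k$, and add a constant $o(1)$ to $U$. This does not affect the argument.

\section{Proof of Proposition \ref{step1}}

\subsection{Preliminaries}
The constant $\theta$ cancels from all claims, so we set $\theta=0$ in this section and the next. In case (B) we may assume that $w$ is bounded. Indeed, our estimates are uniform in $w$. For fixed $\nu$, replacing $w$ by $\min(w,m)$ and letting $m\to\infty$ gives convergence of $\lambda$ and, by monotone convergence of forms, trace norm convergence of $e^{-H}$. The moment bound \eqref{moments} below then gives convergence of the $K_p$.

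Let $\G_M$ be the event $\|u\|_\infty^2+\nu\|\nabla u\|_\infty^2\leq M$, and put $\G=\G_{L^4}$.

\begin{lemma}\label{good}
For $M\geq L^3$ we have $\P(\G_M^c)\leq e^{-cM/L}$.
\end{lemma}
\begin{proof}
The Sobolev inequality on squares of side about $\sqrt\nu$ gives
\[
\|f\|_\infty\leq C\nu^{-1/q}\big(\|f\|_q+\sqrt\nu\|\nabla f\|_q\big),
\]
uniformly in $q\geq4$. The Gaussians $u(x)$, $\sqrt\nu\nabla u(x)$ and $\nu\nabla^2u(x)$ have variance $O(L)$. So for $q\geq L$, the $L^q(\P)$-norm of $\|u\|_\infty+\sqrt\nu\|\nabla u\|_\infty$ is at most $C\sqrt{qL}$. Apply Markov's inequality with $q=cM/L$.
\end{proof}

We have $U\geq\frac\lambda2(\int\rho)^2-\alpha\int\rho\geq-CL^2$, and $\E U\leq CL^2$. By Jensen's inequality and Lemma \ref{good},
\begin{equation}\label{crude}
e^{-CL^2}\leq z\leq e^{CL^2},\qquad\frac{\mathrm d\mu}{\mathrm d\P}\leq e^{CL^2},\qquad\mu(\G^c)\leq e^{-cL^3}.
\end{equation}
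For the same reason, every moment of $\|u\|_\infty+\sqrt\nu\|\nabla u\|_\infty$ under $\mu$ is at most a power of $L$. In particular $\|\gamma_p^\nu\|_\infty+\sqrt\nu\|\nabla\gamma_p^\nu\|_\infty\leq L^C$. On $\G$ we have $|\nabla\rho|\leq L^4/\sqrt\nu$. So if $\mathsf e$ is supported in $B_{\nu^{1/2+c}}$, then
\begin{equation}\label{local}
\langle\rho,\mathsf e*\rho\rangle=\int\mathsf e\int\rho^2+O\big(\nu^cL^8\|\mathsf e\|_1\big)\qquad\text{on }\G .
\end{equation}

The free state is $\Omega^{(0)}=\E|\Psi_u\rangle\langle\Psi_u|$, mode by mode \cite{Glauber}. In the state $\Psi_u$, the particle positions form a Poisson process of intensity $\rho/\nu$ (compare \cite{Macchi}), whose expectation we denote by $\mathbf E_u$. Let $W$ be a function of the positions that is bounded in each $n$-particle sector. The Golden--Thompson inequality $\Tr e^{-A-W}\leq\Tr(e^{-A}e^{-W})$ then gives
\begin{equation}\label{GT}
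\Tr e^{-H^{(0)}-W}\leq Z^{(0)}\,\E\,\mathbf E_ue^{-W}.
\end{equation}
Our first goal is the upper bound
\begin{equation}\label{upper}
\Z\leq(1+C\nu^c)\,z .
\end{equation}
By \eqref{crude}, additive errors of size $e^{-cL^3}$ are negligible in \eqref{upper}.

\subsection{The upper bound for long ranges}
Assume (A) with $\eps\geq\nu^{5/9}$, and apply \eqref{GT} with $W=H-H^{(0)}$. Since $\sum_{i,j}v^\eps(x_i-x_j)\geq n^2$, we have
\[
W\geq-C(L+\nu\eps^{-2})^2\geq-C\nu^{-2/9}.
\]
By Lemma \ref{good} we may therefore restrict to $\G_M$ with $M=\nu^{-1/4}$.

Put $\sigma=\nu\sum_i\delta_{x_i}$, $\varphi=\alpha-gv^\eps*\rho$ and $\beta_0=g\nu^2v^\eps(0)/2$. Then $|\varphi|\leq CM$, and
\[
-W=-\frac g2\langle\sigma-\rho,v^\eps*(\sigma-\rho)\rangle+\frac g2\langle\rho,v^\eps*\rho\rangle+\sum_i\big(\nu\varphi(x_i)+\beta_0\big).
\]
Let $\xi$ be the real centred Gaussian field with covariance $gv^\eps$. The exponential of the first term equals $\mathbf E_\xi e^{i\langle\xi,\sigma-\rho\rangle}$. We perform the Poisson average and take absolute values inside $\mathbf E_\xi$. This gives
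\[
\mathbf E_ue^{-W}\leq e^{\frac g2\langle\rho,v^\eps*\rho\rangle}\,\mathbf E_\xi\exp\Big(\frac1\nu\int\rho\,\big(e^{\nu\varphi+\beta_0}\cos\nu\xi-1\big)\Big).
\]
Partition $\Lambda$ into squares $Q$ of side between $\eps$ and $2\eps$, with an even number of squares in each row. Since $\mathbf E_\xi\cos\nu\xi=e^{-\beta_0}$, the last exponent equals
\[
\frac1\nu\int\rho\,(e^{\nu\varphi}-1)-\sum_Q(Y_Q-\mathbf E_\xi Y_Q),\qquad Y_Q=\frac1\nu\int_Q\rho\,e^{\nu\varphi+\beta_0}(1-\cos\nu\xi)\geq0 .
\]
The first term is at most $\int\rho\varphi+C\nu M^3$.

The squares split into four classes, and within each class the $Y_Q$ are independent, because $v^\eps$ vanishes outside $B_\eps$. For $Y\geq0$, the inequality $e^{-y}\leq1-y+y^2/2$ gives $\mathbf Ee^{-4(Y-\mathbf EY)}\leq e^{8\mathbf EY^2}$. Moreover $\mathbf E_\xi Y_Q^2\leq C(\eps^2M\beta_0/\nu)^2\leq C\nu^2M^2$. By H\"older's inequality over the four classes, and since $g\geq\lambda$,
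\[
\mathbf E_ue^{-W}\leq\exp\big(-U+C\nu M^3+C\nu^2\eps^{-2}M^2\big)\leq e^{-U+C\nu^{1/4}}\qquad\text{on }\G_M .
\]
This proves \eqref{upper} in this case.

\subsection{A Dyson-type bound}\label{sec:dyson}
Now assume (A) with $\eps<\nu^{5/9}$, or (B). Let $\delta=\nu^{1/180}$ in the first case, and $\delta=\nu^{\min(b,1/18)/10}$ in the second. In both cases $w$ has range at most $\delta^{10}\sqrt\nu$. We set
\[
R\asymp\delta^8\sqrt\nu\quad(1/R\in\mathbb N),\qquad R_0=\delta^9\sqrt\nu,\qquad r_0=\nu^5,\qquad t=\lambda\nu/\delta .
\]
For a configuration $\x\in\Lambda^n$, let $d_i=\min_{j\neq i}|x_i-x_j|$, and let $n_Q$ be the number of points in a set $Q$.

We first deal with the negative part of $w$ in case (A). Let $\ell=N\eps$, where $N\asymp\delta^{-1/14}$ and $1/\ell\in\mathbb N$. Define
\[
\chi(x)=(1-|x^1|/\ell)_+(1-|x^2|/\ell)_+,\qquad\tilde w=(1-1/N)\,g\nu\,\ell^{-2}\chi .
\]
In case (B), put $\tilde w=w$. Let $\mathcal W(\x)$ be the maximum of $\sum_{\{i,j\}\in\mathfrak m}\tilde w(x_i-x_j)$ over all families $\mathfrak m$ of disjoint pairs.

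\begin{lemma}\label{sign}
In case (A), for all $\psi\in H^1(\Lambda^n)$,
\[
\int\sum_{i<j}w(x_i-x_j)|\psi|^2+\frac\nu\delta\sum_i\int\1_{d_i<2\ell}\,|\nabla_i\psi|^2\geq\int\mathcal W|\psi|^2 .
\]
In case (B) the same holds without the gradient term.
\end{lemma}
\begin{proof}
Case (B) is trivial. In case (A), put $v'=v^\eps/\chi$ on $B_\eps$ and $v'=0$ elsewhere. Then $|v'-v^\eps|\leq CN^{-1}\eps^{-2}\1_{B_\eps}$. We claim that for a square $Q$ of side $\ell$, any $m\geq2$ and any $\psi\in H^1(Q^m)$,
\begin{equation}\label{box}
CN^{13}\|\nabla\psi\|^2+\int Y|\psi|^2\geq\frac{1-1/N}{\ell^2}\Big\lfloor\frac m2\Big\rfloor\|\psi\|^2,\qquad Y=\sum_{i<j}v'(x_i-x_j).
\end{equation}

There is a Schwartz function $v_0\geq0$ with $\hat v_0\leq\hat v$ and $v_0\geq c$ on $B_1$. For instance, take a small multiple of the squared modulus of the Fourier transform of a narrow nonnegative bump. Let $P$ be the number of ordered pairs $(i,j)$ with $|x_i-x_j|\leq\eps$, including those with $i=j$. Comparing $v$ with $v_0$ gives $\sum_{i,j}v^\eps(x_i-x_j)\geq c\eps^{-2}P$. Hence $2Y\geq\eps^{-2}(cP-Cm)$, because $N$ is large. Dividing $Q$ into $O(N^2)$ squares of diameter at most $\eps$ shows that $P\geq cm^2/N^2$. So if $m\geq C_1N^2$ for a large constant $C_1$, then $2Y\geq\eps^{-2}m$ pointwise, and \eqref{box} holds.

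If $m<C_1N^2$, then $\|Y\|_\infty\leq CN^6\ell^{-2}$. The mean of $Y$ over $Q^m$ is $\binom m2\ell^{-2}$, since $\int v'\chi=1$. Let $\psi_0$ be the mean of $\psi$. By the Poincar\'e inequality,
\[
\Big|\int Y|\psi|^2-\binom m2\frac{\|\psi\|^2}{\ell^2}\Big|\leq C\|Y\|_\infty\|\psi\|\,\|\psi-\psi_0\|\leq\frac{\|\psi\|^2}{N\ell^2}+CN^{13}\|\nabla\psi\|^2 .
\]
This proves \eqref{box}.

Now tile $\Lambda$ by squares of side $\ell$, shifted uniformly at random. Two points $x,y$ lie in the same square with probability $\chi(x-y)$. On each cell of the induced partition of $\Lambda^n$, apply \eqref{box} to the variables in each square with $n_Q\geq2$. Multiply by $g\nu$ and average over the shift. The potential term becomes $\sum_{i<j}w(x_i-x_j)$. The gradient $\nabla_i$ occurs only where $d_i<2\ell$, with coefficient $Cg\nu N^{13}\leq\nu/\delta$. Finally, for any family $\mathfrak m$ of disjoint pairs, the average of $\sum_Q\lfloor n_Q/2\rfloor$ is at least $\sum_{\{i,j\}\in\mathfrak m}\chi(x_i-x_j)$.
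\end{proof}

The next lemma uses almost all of the kinetic energy only at distances below $r_0$. At larger distances it uses the tiny fraction $t$.

\begin{lemma}\label{onebody}
Let $\Theta=(1-4\delta)\1_{B_{r_0}}+t$. For $\varphi\in H^1(B_{R_0})$ with mean $\varphi_\partial$ over $\partial B_{R_0}$,
\[
\mathcal Q(\varphi):=\int_{B_{R_0}}\Theta|\nabla\varphi|^2+\tilde w|\varphi|^2\geq(1-\nu^c)\,\lambda\nu\,|\varphi_\partial|^2 .
\]
\end{lemma}
\begin{proof}
In case (B), let $f$ be the minimizer in \eqref{scat} for $r=R_0$. The minimum is $E_0=\lambda\nu(1+O(\nu L))$. The function $f$ is radial and nonnegative, and $\Delta f=wf$. Therefore
\begin{equation}\label{flux}
0\leq2\pi|x|\,\partial_{|x|}f(x)=\int_{B_{|x|}}wf\leq E_0,
\end{equation}
with equality on the right at $|x|=R_0$. Integrating by parts gives $E_0\varphi_\partial=\int\nabla f\cdot\nabla\varphi+wf\varphi$. By the Cauchy--Schwarz inequality and \eqref{flux},
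\[
E_0^2|\varphi_\partial|^2\leq\mathcal Q(\varphi)\int\big(\Theta^{-1}|\nabla f|^2+wf^2\big)\leq\mathcal Q(\varphi)\Big(\frac{E_0}{1-4\delta}+\frac{CE_0^2L}t\Big).
\]
The claim follows since $E_0/t\leq2\delta$.

In case (A), let $\varphi_*=\int\tilde w\varphi/\int\tilde w$. Apply the $L^1$ Poincar\'e and trace inequalities on $B_{2\ell}$, and integrate along rays outside $B_{2\ell}$. This gives $|\varphi_\partial-\varphi_*|\leq\int\mathsf j\,|\nabla\varphi|$, where $\mathsf j=C/\ell$ on $B_{2\ell}$ and $\mathsf j=1/(2\pi|x|)$ elsewhere in $B_{R_0}$. Also $|\varphi_*|^2\leq\int\tilde w|\varphi|^2/\int\tilde w$. By the Cauchy--Schwarz inequality,
\[
|\varphi_\partial|^2\leq\mathcal Q(\varphi)\Big(\frac1{\int\tilde w}+\int\frac{\mathsf j^2}\Theta\Big)
\leq\mathcal Q(\varphi)\Big(\frac1{(1-1/N)g\nu}+\frac{\log\eps^{-1}}{2\pi(1-4\delta)}+\frac{CL}t\Big).
\]
By \eqref{lambdaA}, the last bracket is at most $(1+\nu^c)/(\lambda\nu)$.
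\end{proof}

\begin{lemma}\label{dyson}
Tile $\Lambda$ by squares $Q$ of side $R$, and put $\Theta_i=(1-3\delta)\1_{d_i<r_0}+Ct\,\1_{d_i<2R}$. There is $\lambda'=(1-\nu^c)\lambda$ such that for all $n$ and all $\psi\in H^1(\Lambda^n)$,
\[
\frac12\sum_i\int\Theta_i|\nabla_i\psi|^2+\int\sum_{i<j}w(x_i-x_j)|\psi|^2\geq\frac{\lambda'\nu}{R^2}\int\sum_Q\Big\lfloor\frac{n_Q}2\Big\rfloor|\psi|^2 .
\]
\end{lemma}
\begin{proof}
First let $\psi\in H^1(Q^2)$, with mean $\psi_0$. Let $Q'$ be the set of $y$ with $y+B_{R_0}\subset Q$, so that $|Q'|\geq(1-C\delta)R^2$. For $y\in Q'$, let $\psi_\partial(y)$ be the mean of $\psi(\cdot,y)$ over the circle $y+\partial B_{R_0}$.

This mean differs from the mean of $\psi(\cdot,y)$ over $Q$ by at most $CL\|\nabla_x\psi(\cdot,y)\|$. To see this, use the trace inequality on the disc, and the Poincar\'e inequality along a chain of $O(L)$ nested squares in $Q$ whose sides at most double. In two dimensions the constants do not depend on the scale. The Poincar\'e inequality on $Q^2$ then gives
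\[
\|\psi_\partial-\psi_0\|_{L^2(Q')}\leq CL\|\nabla\psi\|,\qquad R^2|\psi_0|^2\geq R^{-2}\|\psi\|^2-C\|\nabla\psi\|^2 .
\]
Hence
\[
\int_{Q'}|\psi_\partial|^2\geq(1-C\sqrt\delta)R^{-2}\|\psi\|^2-C\delta^{-1/2}L^2\|\nabla\psi\|^2 .
\]
Note that $C\lambda\nu\delta^{-1/2}L^2\leq t/2$. We apply Lemma \ref{onebody} for each $y\in Q'$, and average with the same bound for $x$ and $y$ exchanged. The result is
\begin{equation}\label{twobody}
\int_{Q^2}\tfrac12\big(\Theta(x-y)+t\big)|\nabla\psi|^2+\tilde w(x-y)|\psi|^2\geq\frac{\lambda'\nu}{R^2}\|\psi\|^2 .
\end{equation}

For general $n$, start from Lemma \ref{sign}. On each cell of the induced partition of $\Lambda^n$, choose $\lfloor n_Q/2\rfloor$ disjoint pairs of particles in each square $Q$. Bound $\mathcal W$ from below by the sum over these pairs, and apply \eqref{twobody} to each pair. Each gradient is used at most once, with weight at most $(1-4\delta)\1_{d_i<r_0}+2t\1_{d_i<2R}$.

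In case (A) there remains the weight $2\nu\delta^{-1}\1_{d_i<2\ell}$ from Lemma \ref{sign}. If $2\ell\leq r_0$, it is at most $\delta\1_{d_i<r_0}$. Otherwise $\eps\geq\nu^6$ and $\lambda\geq g/2$, so it is at most $Ct\1_{d_i<2R}$.
\end{proof}

\subsection{The upper bound for short ranges}
We keep the setting of Section \ref{sec:dyson}. Put $\beta=\lambda'\nu^2/R^2\asymp\lambda\nu\delta^{-16}$, and note that $\Theta_i\leq1-2\delta$.

\smallskip\noindent\emph{Large particle numbers.} If $n>\nu^{-3}$, then $\beta\sum_Q\lfloor n_Q/2\rfloor\geq\beta n/4\geq\nu\alpha n$. By Lemma \ref{dyson}, $H\geq\nu\,\mathrm d\Gamma(\kappa-\delta\Delta)$ in these sectors. Their contribution to $Z$ is at most
\[
e^{-\kappa\nu^{-2}/2}\Tr e^{-\nu\,\mathrm d\Gamma(\kappa/2-\delta\Delta)}\leq e^{-\kappa\nu^{-2}/2+C/(\delta\nu)} .
\]
This is negligible, since $Z^{(0)}\geq1$. From now on $n\leq\nu^{-3}$.

\smallskip\noindent\emph{Separating the thermal momenta.} Let $s=\delta\sqrt\nu$. Choose a radial $\vartheta\in C_c^\infty(\mathbb R^2;[0,1])$ equal to $1$ on $B_1$. Let $\mathsf k=\sum_k\vartheta(sk)e_k$, so that $|\nabla\mathsf k(x)|\leq Cs^{-3}(1+|x|/s)^{-3}$. Write $\psi=\psi'+\mathsf k*\psi$, with the convolution acting on $x_i$. By the Cauchy--Schwarz inequality,
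\begin{equation}\label{split}
\int\Theta_i|\nabla_i\psi|^2\leq(1-\delta)\|\nabla_i\psi'\|^2+\frac C{\delta s}\int\big(|\nabla\mathsf k|*\Theta_i\big)|\psi|^2 .
\end{equation}
Subtracting the first term from the kinetic energy leaves the one-body operator $\tilde h$ with eigenvalues
\[
\tilde h_k=\kappa+2\pi^2|k|^2\big(1-(1-\delta)(1-\vartheta(sk))^2\big).
\]

Call a configuration \emph{regular} if no disc of radius $s$ contains more than $M=\delta^{-9}$ points. For every configuration, $|\nabla\mathsf k|*\Theta_i\leq Cnr_0^2s^{-3}+Ct/s$. For a regular one, the last term improves to $CtMR^2s^{-3}$. We have
\[
\frac{Cn^2r_0^2}{\delta s^4}\leq1,\qquad\frac t{\delta s^2}=\lambda\delta^{-4},\qquad\frac{MR^2}{s^2}\asymp\delta^5 .
\]
Define
\[
W_{\alpha'}=\beta\sum_Q\lfloor n_Q/2\rfloor-\nu\alpha'n,\qquad\alpha_1=\alpha+C\lambda\delta,\qquad\alpha_2=C\lambda\delta^{-4}.
\]
Lemma \ref{dyson} and \eqref{split} give
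\begin{equation}\label{Hlower}
H\geq\nu\,\mathrm d\Gamma(\tilde h)+W-\nu,
\end{equation}
where $W=W_{\alpha_1}$ on regular configurations and $W=W_{\alpha_2}$ on all others.

For $|k|\leq1/s$ we have $\tilde h_k=h_k$. For $|k|>1/s$ we have $\nu h_k\geq\nu\tilde h_k\geq|sk|^2/\delta$. So the free partition function of $\tilde h$ is at most $(1+\nu)Z^{(0)}$. Let $\tilde u$ be defined like $u$, with $\tilde h$ in place of $h$ and the same $X_k$. The $C^1$-norm of $\tilde u-u$ is at most $C\sum_{|k|>1/s}|k|e^{-|sk|^2/(2\delta)}|X_k|$. Hence the event $\mathcal A=\{\|\tilde u-u\|_{C^1}\leq\nu\}$ has probability at least $1-e^{-1/\nu}$. By \eqref{Hlower} and \eqref{GT} for $\tilde h$, it remains to show that
\begin{equation}\label{goal}
\E\,\mathbf E_{\tilde u}e^{-W}\leq(1+C\nu^c)\,z .
\end{equation}

\noindent\emph{The Poisson average.} Let $n$ be a Poisson variable with mean $m$, and put $y=e^{-\beta/2}$. Summing over even and odd $n$ separately, we get
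\[
\mathbf Ee^{-\beta\lfloor n/2\rfloor}=e^{-m(1-y)}\Big(1+(y^{-1}-1)\frac{1-e^{-2my}}2\Big)\leq\exp\Big(-\frac{\beta e^{-\beta}}2\,\frac{m^2}{1+m}\Big).
\]
Here we used $(1-e^{-2x})/2\leq x/(1+x)$ for $x\geq0$, and $y^{-1}-1\geq\beta/2$. Inserting a factor $e^{\nu\alpha'n}$ with $\alpha'\geq0$ multiplies the expectation by $\exp((e^{\nu\alpha'}-1)m)$ and increases the mean $m$. Let $\rho_Q$ be the mean of $|\tilde u|^2$ over $Q$. The $n_Q$ are independent, with means $R^2\rho_Q/\nu$. So for $0\leq\alpha'\leq2\alpha_2$,
\begin{equation}\label{poisson}
\log\mathbf E_{\tilde u}e^{-W_{\alpha'}}\leq\sum_QR^2\Big[(1+\nu\alpha')\,\alpha'\rho_Q-\frac{\lambda'e^{-\beta}}2\,\frac{\rho_Q^2}{1+R^2\rho_Q/\nu}\Big]\leq\frac{C\alpha'^2}\lambda .
\end{equation}
For the last step, note that the bracket is negative if $\rho_Q\geq\nu/R^2$, because $\alpha'\ll\lambda\nu/R^2$. Otherwise it is at most $2\alpha'\rho_Q-\lambda\rho_Q^2/8$.

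Doubling $\lambda'$ and $\alpha'$ in \eqref{poisson} gives $\mathbf E_{\tilde u}e^{-2W_{\alpha_2}}\leq\exp(C\delta^{-8})$ for every $\tilde u$. On $\G_M\cap\mathcal A$, the mean number of points in a disc of radius $2s$ is $O(\delta^2M)$. By Lemma \ref{good}, a Poisson tail bound and a union bound over $O(s^{-2})$ discs, irregular configurations have total probability at most $\exp(-c\delta^{-9}/L)$. By the Cauchy--Schwarz inequality, their contribution to \eqref{goal} is at most $e^{-L^3}$.

For $\alpha'=\alpha_1$, the right-hand side of \eqref{poisson} is $O(L^2)$. So we may restrict to $\G\cap\mathcal A$. On this event $\rho_Q=\rho(x)+O(\nu^c)$ for $x\in Q$, and $R^2\rho_Q/\nu\leq\nu^c$. Also $\beta\leq\nu^c$. By \eqref{local}, the middle expression in \eqref{poisson} is then $-U+O(\nu^c)$. This proves \eqref{goal}, and \eqref{upper} is now proved in all cases.

\subsection{The lower bound and the Gibbs state}
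Let $r_0=\nu^5$ as before. We need a Lipschitz function $f:\Lambda\to[0,1]$, radial and equal to $1$ outside $B_{r_0}$, such that $\int(|\nabla f|^2+|w|f^2)\leq C\nu$ and
\begin{equation}\label{fprop}
\frac1\nu\langle\rho,\mathsf e*\rho\rangle\leq\lambda\langle\rho,\sv*\rho\rangle+C\nu^c\quad\text{on }\G,\qquad\mathsf e=|\nabla f|^2+wf^2 .
\end{equation}
In case (A) with $\eps\geq r_0$, take $f=1$, since $g-\lambda=O(\nu L)$. In the other cases, by \eqref{local}, it suffices to have $\int\mathsf e\leq\lambda\nu(1+C\nu L)$.
\begin{itemize}
\item In case (A) with $\eps<r_0$, let $f=f_0:=(1+\frac{g\nu}{2\pi}\log\frac{r_0}\eps)^{-1}$ on $B_\eps$, and interpolate linearly in $\log|x|$ to the value $1$ at $|x|=r_0$. Then $\int\mathsf e=g\nu f_0=\lambda\nu(1+O(\nu L))$.
\item In case (B), let $f_1$ be the minimizer in \eqref{scat} for $r=R_0$, extended by $1$. By \eqref{flux}, it is radially nondecreasing, and $f_1(r_0)\geq1-C\nu L$. Take $f=\min(1,f_1/f_1(r_0))$. Then $\int\mathsf e\leq E_0/f_1(r_0)^2$.
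\end{itemize}

Let $J$ be multiplication by $\prod_{i<j}f(x_i-x_j)$. Let $\mu_*$ be $\mu$ conditioned on $\G$, and put
\[
\Omega_*=\int|\Psi_u\rangle\langle\Psi_u|\,\mathrm d\mu_*,\qquad q=\Tr(1-J^2)\Omega_*,\qquad\widetilde\Omega=\frac{J\Omega_*J}{1-q}.
\]
On $\G$ the Poisson intensity is at most $L^4/\nu$. Since $1-J^2\leq\sum_{i<j}\1_{|x_i-x_j|<r_0}$, we get $q\leq\nu^7$. Together with \eqref{crude}, this gives $\|\widetilde\Omega-\Omega_{\rm cl}\|_{\rm tr}\leq\nu$.

\smallskip\noindent\emph{Energy.} For $u\in\G$ we claim that
\[
\langle J\Psi_u,HJ\Psi_u\rangle\leq\langle\Psi_u,H^{(0)}\Psi_u\rangle+\frac1{2\nu}\langle\rho,\mathsf e*\rho\rangle-\alpha\int\rho+C\nu .
\]
Write $f_{ij}=f(x_i-x_j)$. We expand $|\nabla_i(Ju^{\otimes n})|^2$, using $J\leq1$ and $|\nabla_iJ|\leq\sum_{j\neq i}|\nabla f_{ij}|$. We also use
\[
w(x_i-x_j)J^2\leq(wf^2)(x_i-x_j)+(|w|f^2)(x_i-x_j)\sum_{\{k,l\}\neq\{i,j\}}\1_{|x_k-x_l|<r_0}.
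\]
The terms displayed in the claim are Poisson expectations of one-body and two-body sums. Since $\|\nabla f\|_1\leq Cr_0\sqrt\nu$, the four remaining terms are bounded as follows, up to powers of $L$:
\begin{itemize}
\item the terms with one gradient on $J$ and one on $u$, by $\nu^{-3/2}\|\nabla f\|_1$;
\item the terms $|\nabla f_{ij}||\nabla f_{ik}|$ with $j\neq k$, by $\nu^{-2}\|\nabla f\|_1^2$;
\item the terms containing $|w|f^2$, by $\nu^{-2}r_0^2$;
\item the term $\nu\alpha n(1-J^2)$, by $\nu^{-2}r_0^2$.
\end{itemize}
This proves the claim. Since $\langle\Psi_u,H^{(0)}\Psi_u\rangle=\langle u,hu\rangle\leq CL^4/\nu$, the normalization $1-q$ is harmless. By \eqref{fprop},
\begin{equation}\label{energy}
\Tr H\widetilde\Omega\leq\Tr H^{(0)}\Omega_*+\int U\,\mathrm d\mu_*+C\nu^c .
\end{equation}

\noindent\emph{Entropy.} Let $\mathrm S(A)=-\Tr A\log A$. Let $\pi_k$ be the ordered eigenvalues of $\Omega_*$. Since $J^2\leq1$, those of $J\Omega_*J$ are $\pi_k-r_k$, with $0\leq r_k\leq\pi_k$ and $\sum_kr_k=q$. By the subadditivity of $-x\log x$ and Jensen's inequality,
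\[
\mathrm S(\Omega_*)-\mathrm S(J\Omega_*J)\leq\sum_kr_k\log r_k^{-1}\leq2q\log\Big(q^{-1}\sum_k\sqrt{\pi_k}\Big).
\]
By \eqref{crude}, $\Omega_*\leq e^{CL^2}\Omega^{(0)}$. So $\sum_k\sqrt{\pi_k}\leq e^{CL^2}\Tr e^{-H^{(0)}/2}\leq e^{C/\nu}$. It follows that $\mathrm S(\widetilde\Omega)\geq\mathrm S(\Omega_*)-\nu$.

\smallskip\noindent\emph{Conclusion.} Let $\mathcal H$ denote relative entropy. It does not increase under the map that sends a law of $u$ to the corresponding mixture of the states $\Psi_u$. Therefore
\[
\mathcal H(\Omega_*|\Omega^{(0)})\leq\mathcal H(\mu_*|\P)=-\int U\,\mathrm d\mu_*-\log\big(z\,\mu(\G)\big).
\]
Combining this with \eqref{energy} and the entropy bound, we obtain
\[
0\leq\mathcal H(\widetilde\Omega|\Omega)=\Tr H\widetilde\Omega-\mathrm S(\widetilde\Omega)+\log Z\leq\log(\Z/z)+C\nu^c .
\]
Together with \eqref{upper}, this gives $\Z/z=1+O(\nu^c)$ and $\mathcal H(\widetilde\Omega|\Omega)\leq C\nu^c$. Pinsker's inequality $\|\widetilde\Omega-\Omega\|_{\rm tr}^2\leq2\mathcal H(\widetilde\Omega|\Omega)$ yields $\|\Omega-\Omega_{\rm cl}\|_{\rm tr}\leq C\nu^c$.

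Let $\mathcal N$ be the number operator. Apply \eqref{upper} with $\kappa/2$ in place of $\kappa$, which multiplies $Z^{(0)}$ by $e^{O(L)}$. We obtain
\begin{equation}\label{moments}
\Tr\big(e^{\kappa\nu\mathcal N/2}\Omega\big)\leq e^{CL^2}.
\end{equation}
So each moment of $\nu\mathcal N$ in $\Omega$ is at most a power of $L$. The same is true in $\Omega_{\rm cl}$.

Put $\mathsf D=\Omega^{1/2}-\Omega_{\rm cl}^{1/2}$, so that $\Omega-\Omega_{\rm cl}=\Omega^{1/2}\mathsf D+\mathsf D\,\Omega_{\rm cl}^{1/2}$. The Powers--St\o rmer inequality states that $\Tr\mathsf D^2\leq\|\Omega-\Omega_{\rm cl}\|_{\rm tr}$. Hence, for any operator $A$,
\begin{equation}\label{PS}
|\Tr A(\Omega-\Omega_{\rm cl})|\leq C\nu^c\Big((\Tr A^*A\,\Omega)^{1/2}+(\Tr AA^*\,\Omega_{\rm cl})^{1/2}\Big).
\end{equation}
Take for $A$ the second quantization of a $p$-body operator of norm one, multiplied by $\nu^p$. Then $A^*A$ and $AA^*$ are at most $(\nu\mathcal N)^{2p}$. By duality, $\|K_p-\gamma_p^\nu\|_{\rm tr}\leq C\nu^c$. \qed

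\section{Proof of Proposition \ref{step3}}

\subsection{The loop representation}
Let $\hk_r$ be the kernel of $e^{r\Delta/2}$ on $\Lambda$. Let $\mathbb W^r_{x,y}$ be the Brownian bridge measure of duration $r$ and total mass $\hk_r(x-y)$. All durations $r$ below run over $\{\nu,2\nu,\dots\}$.

Let $\M=\M_{\x,\y}$ be the product of the following two measures. The first is the law of the Poisson process of loops with intensity $\sum_r\frac\nu re^{-\kappa r}\int\mathrm dx\,\mathbb W^r_{x,x}$. The second is the measure
\[
\sum_{\pi\in S_p}\bigotimes_{i=1}^p\Big(\nu\sum_re^{-\kappa r}\,\mathbb W^r_{x_i,y_{\pi(i)}}\Big)
\]
on $p$ open paths. Cut all paths into \emph{legs} $\omega:[0,\nu]\to\Lambda$, and put
\[
\V=\sum_{\{\omega,\tilde\omega\}}\int_0^\nu w\big(\omega(t)-\tilde\omega(t)\big)\,\mathrm dt-\nu\alpha\,\#\{\text{legs}\},
\]
where the sum runs over pairs of distinct legs. Ginibre's representation \cite{Ginibre} states that
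\[
K_p(\x,\y)=\Z^{-1}\M[e^{-\V}].
\]
For $p=0$, the starting points of the legs under $\Z^{-1}e^{-\V}\M$ have the law of the particle positions in $\Omega$.

The \emph{doubled} system $(2w,2\alpha)$ has energy $2\V$. Its coupling constant lies between $\lambda$ and $2\lambda$, by \eqref{lambdaA} or by \eqref{scat} with $r=1$. So it satisfies the assumptions of Proposition \ref{step1}. By \eqref{crude}, both systems have relative partition function $e^{O(L^2)}$.

\begin{lemma}\label{smear}
We have $\|\Sm K_p\|_\infty\leq L^C$ and $\|\Sm K_p-\Sm\gamma_p^\nu\|_\infty\leq C\nu^c$.
\end{lemma}
\begin{proof}
Let $Y_x=\nu\sum_i\hk_\nu(x-x_i)$, a function of the particle positions. Since $\nu\hk_\nu\leq C$, the Poisson formula and Jensen's inequality give
\[
\Tr\big(e^{Y_x/(4\rn)}\Omega^{(0)}\big)\leq\E\exp\Big(\frac{(\hk_\nu*\rho)(x)}{2\rn}\Big)\leq\E e^{|u(0)|^2/(2\rn)}=2 .
\]
By the Cauchy--Schwarz inequality in $\M$ with $p=0$, we get $\Tr(e^{Y_x/(8\rn)}\Omega)\leq e^{CL^2}$. So each moment of $Y_x$ in $\Omega$ is at most a power of $L$. As $K_p$ is a positive operator, $|K_p(\x,\y)|^2\leq K_p(\x,\x)K_p(\y,\y)$. Therefore
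\[
\|\Sm K_p\|_\infty\leq\sup_\x\int\prod_i\hk_\nu(x_i-y_i)\,K_p(\y,\y)\,\mathrm d\y\leq\sup_\x\Tr(Y_{x_1}\cdots Y_{x_p}\Omega)\leq L^C .
\]

Next, let $b_x=\sqrt\nu\,a(e^{-\nu h}\delta_x)$, so that $[b_x,b_y^*]=O(1)$. Apply \eqref{PS} with $A=b^*_{y_1}\cdots b^*_{y_p}b_{x_1}\cdots b_{x_p}$. After normal ordering, the traces on the right-hand side are combinations, with bounded coefficients, of values of $\Sm K_j$ and $\Sm\gamma_j^\nu$ with $j\leq2p$. So they are at most $L^C$.
\end{proof}

Call the first and last legs of the open paths \emph{end legs}. Let $\V'$ be defined like $\V$, with all end legs deleted. Put
\[
\M'=\Z^{-1}e^{-\V'}\M,\qquad K'_p(\x,\y)=\M'[1].
\]
Open paths of duration $\nu$ or $2\nu$ do not appear in $\V'$. Every longer one consists of two free legs attached to a shorter open path. Hence
\[
K'=T_\Sigma\,\Sm K,\qquad\Sigma=\nu(e^{-\nu h}+e^{-2\nu h})=G_\nu-\Sm G_\nu .
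\]
By Lemma \ref{smear}, $\|K'_p\|_\infty\leq L^C$, and
\[
T_{-G_\nu}K'=T_{-\Sm G_\nu}\Sm K=T_{-\Sm G_\nu}\Sm\gamma^\nu+O(\nu^c)=\Sm\widehat\gamma^\nu+O(\nu^c).
\]
This is the second claim in (ii). If $w\geq0$, then $\V\geq\V'-2p\nu\alpha$. So $0\leq K_p\leq2K_p'$, which proves (i).

The bound on $K'_p$ for the doubled system gives $\M[e^{-2\V'}]\leq e^{CL^2}$. By the H\"older and Cauchy--Schwarz inequalities, for any $Y\geq0$ and $q\geq1$,
\begin{equation}\label{holder}
\M'[Y]\leq L^C\,\M'[Y^q]^{1/q}\leq L^Ce^{CL^2/q}\,\M[Y^{2q}]^{1/(2q)} .
\end{equation}

\subsection{The end legs}

\begin{lemma}\label{khas}
Let $\omega$ be the first, or the last, leg of the $i$th open path. Let $\mathsf U(t,\cdot)\geq0$, $t\in[0,\nu]$, be a potential that may depend on $\omega$. Suppose that $\|\mathsf U(t,\cdot)\|_1\leq A$ and $\|\mathsf U(t,\cdot)\|_\infty\leq A/\sigma$, where $\sigma\leq1/2$, $AL\leq1$ and $A\log\sigma^{-1}\to0$. Then
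\[
\M\Big[\exp\sum_{\tilde\omega\neq\omega}\int_0^\nu\mathsf U\big(t,\tilde\omega(t)\big)\,\mathrm dt\Big]\leq CL^p .
\]
\end{lemma}
\begin{proof}
Fix $\omega$, and extend $\mathsf U$ periodically in time. We have
\[
\int_0^1\sup_t\|\hk_s*\mathsf U(t,\cdot)\|_\infty\,\mathrm ds\leq CA\int_0^1\min(\sigma^{-1},s^{-1})\,\mathrm ds=o(1).
\]
We use Khasminskii's lemma \cite{Simon}: if a nonnegative time integral along Brownian motion has expectation at most $\beta<1$ from every starting point and time, then its $m$th moment is at most $m!\,\beta^m$. By this and the Markov property, the expectation of $e^{2\int\mathsf U}$ over a time interval of length $r$ is at most $2e^{\kappa r/2}$. The same holds for the time-reversed potential. Splitting a bridge into two halves and using the Cauchy--Schwarz inequality, we get
\[
\int\mathbb W^r_{x,y}\,e^{\int\mathsf U}\leq C(1+r^{-1})\,e^{\kappa r/2},
\]
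for any initial time. Moreover, $\nu\sum_r(1+r^{-1})e^{-\kappa r/2}\leq CL$.

So each of the other open paths contributes a factor at most $CL$. The same is true of the rest of the $i$th path, after which the integral over $\omega$ has mass at most one. If the $i$th path has only one leg, it contributes at most $\nu\|\hk_\nu\|_\infty\leq C$.

The loops contribute the exponential of
\[
\sum_r\frac\nu re^{-\kappa r}\int\mathrm dx\int\mathbb W^r_{x,x}\big(e^{\int\mathsf U}-1\big)\leq\sum_r\frac\nu re^{-\kappa r}\cdot rA\cdot C(1+r^{-1})e^{\kappa r/2}\leq CAL .
\]
Here we used $e^Y-1\leq Ye^Y$, and rerooted the loop at the time appearing in the factor $Y=\int\mathsf U$.
\end{proof}

We now prove the first claim in (ii). Put $q=L^{3/2}$, so that $e^{CL^2/q}=e^{C\sqrt L}$ is smaller than any power of $\nu^{-1}$. Write
\[
\V-\V'=D_0+D_1 .
\]
Here $D_0$ consists of the interactions among the first legs during $[0,t_0]$, and among the last legs during $[\nu-t_0,\nu]$. Let $\bar D$ be $2p\nu\alpha$ plus the sum of $\int_0^\nu|w|(\omega-\tilde\omega)$ over all pairs that contain an end leg. Then $|D_0|+|D_1|\leq\bar D$, and
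\begin{equation}\label{D1}
\big|K_p-\M'[e^{-D_0}]\big|\leq\M'\big[e^{\bar D}|D_1|\big]\leq\M'[e^{4\bar D}]^{1/2}\,\M'\big[|D_1|^{1/2}\big]^{1/2}.
\end{equation}
Apply H\"older's inequality over the $2p$ end legs, and Lemma \ref{khas} with $\mathsf U(t,x)=16pq\,|w|(x-\omega(t))$. Here $A=Cq\nu$ and $\sigma=\eps^2$, which is allowed because $q\eta\to0$. We get $\M[e^{8q\bar D}]\leq CL^p$. By \eqref{holder}, $\M'[e^{4\bar D}]\leq e^{C\sqrt L}$.

Next, $|D_1|\leq2p\nu\alpha+D_2+D_3$. Here $D_2$ is the part of the sum in $\bar D$ coming from times in $[t_0,\nu-t_0]$, and $D_3$ is the part coming from the other times, without the terms present in $D_0$.

To bound $D_2$, fix an end leg $\omega$. Under $\M'$, given its endpoints and all other legs, it is a Brownian bridge. Its density $\pi_t$ at a time $t\in[t_0,\nu-t_0]$ is at most $C/t_0$. So the conditional expectation of the terms of $D_2$ that involve $\omega$ is
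\[
Y=\sum_{\tilde\omega\neq\omega}\int_{t_0}^{\nu-t_0}(|w|*\pi_t)\big(\tilde\omega(t)\big)\,\mathrm dt .
\]
Lemma \ref{khas} with $A=C\sqrt\nu$ and $\sigma=t_0$ gives $\M[e^{Y/\sqrt\nu}]\leq CL^p$. Hence $\M[Y^{2q}]^{1/(2q)}\leq Cq\sqrt\nu$. By \eqref{holder}, $\M'[D_2]\leq\nu^{1/3}$.

To bound $D_3$, we check that the $\M$-integral of its integrand at each fixed time is at most $\nu^{-C}$. The legs of loops have mean density $\rn/\nu$, and $\|w\|_1\leq C\nu$, which takes care of pairs involving a loop. For a pair on two different open paths, one of the two points is at time distance at least $\nu/2$ from both ends of its path, because the terms of $D_0$ are excluded. So its density is at most $C\nu^{-2}$. Two points on the same open path cut it into three pieces, of which the middle one and at least one other have duration at least $\nu/2$. We bound these two heat kernels by $C/\nu$, and integrate $|w|$ and the third kernel. The sums over legs and durations cost only a power of $\nu$.

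Thus $\M[D_3]\leq Ct_0\nu^{-C}$. By \eqref{holder} with exponent $1$ in place of $q$,
\[
\M'[D_3^{1/2}]\leq e^{CL^2}\M[D_3]^{1/2}\leq\nu .
\]
So \eqref{D1} is $O(\nu^c)$.

It remains to compute $\M'[e^{-D_0}]$. Condition on everything except the interiors of the end legs. Consider the initial pieces, and the time-reversed final pieces, of duration $t_0$ of the open paths. Their law has a density with respect to that of $2p$ independent Brownian motions started at $\x$ and $\y$. This density is a product of ratios $\hk_{\nu-jt_0}(x')/\hk_\nu(x)$, with $j\in\{1,2\}$, where $|x-x'|$ is at most the sum of the displacements of the pieces. On the torus, $|\nabla\log\hk_t|\leq C/t$ and $|\partial_t\log\hk_t|\leq C/t^2$ for $t\leq1$. So the density is $1+O(\nu)$ in $L^2$, uniformly in the conditioning.

For the Brownian motions in \eqref{F}, we have $\mathbf E\int_0^{t_0}|w|(\mathsf B_i-\mathsf B_j)\leq C\eta$ for all starting points. Khasminskii's lemma gives
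\begin{equation}\label{Imom}
\mathbf E|I_{ij}|^m\leq m!\,(C\eta)^m .
\end{equation}
In particular $e^{-D_0}$ is bounded in $L^2$ under the Brownian law. Its conditional expectation under $\M'$ is therefore $F(\x)F(\y)+O(\nu)$. Integrating against $\M'$ completes the proof. \qed

\section{Proof of Theorems \ref{main} and \ref{uniform}}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{main}]
The trace norm dominates the $L^2$-norm of the kernel. So Propositions \ref{step1} and \ref{step2} give $\Z\to\zeta$ and $K_p\to\gamma_p$ in $L^2$. The operator $\widehat K_1-\widehat\gamma_1^\nu=K_1-\gamma_1^\nu$ is translation invariant, so its kernel is bounded by its trace norm:
\begin{equation}\label{K1}
\|K_1-\gamma_1^\nu\|_\infty\leq C\nu^c .
\end{equation}
Hence $\widehat K_1\to\widehat\gamma_1$ uniformly. If $w\geq0$, Proposition \ref{step3}(i) gives $\|K_p-\gamma_p^\nu\|_\infty\leq L^C$. Interpolating with the bound $C\nu^c$ in $L^2$ gives convergence in every $L^r$, $r<\infty$.
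\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
Clearly (i) implies (ii). Condition (iii) reads $\eta L^2\to0$. Whenever $\eta L^2$ is bounded, Proposition \ref{step3}(ii) applies. In that case $\widehat K':=T_{-G_\nu}K'$ satisfies $\widehat K'_p\to\widehat\gamma_p$ uniformly, by Proposition \ref{step2} and the continuity of $\widehat\gamma_p$.

\smallskip\noindent\emph{(iii) implies (i).} Expand the product $\prod_{i<j}(1+(e^{-I_{ij}}-1))$ in \eqref{F}. For $I\subset\{1,\dots,p\}$ this gives
\[
F(\x_I)=\sum_{A\subset I}\Phi(\x_A),
\]
where $\Phi(\x_A)$ is the sum over the graphs on $A$ without isolated vertices, and $\Phi(\x_\emptyset)=1$. Such a graph has at least $|A|/2$ edges. By \eqref{Imom} and H\"older's inequality, $|\Phi(\x_A)|\leq C\eta^{|A|/2}$.

Insert this and Proposition \ref{step3}(ii) into $\widehat K=T_{-G_\nu}K$. We get
\[
\widehat K_p(\x,\y)=\sum_{A,A'}\Phi(\x_A)\Phi(\y_{A'})\,\mathcal R_{A,A'}+O(\nu^c).
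\]
Here $\mathcal R_{A,A'}$ is the sum \eqref{T} for $T_{-G_\nu}K'$, restricted to matchings that avoid the indices $A$ of $\x$ and $A'$ of $\y$.

Now substitute $K'=T_{G_\nu}\widehat K'$. An edge that touches neither $A$ nor $A'$ occurs once with weight $G_\nu$ and once with weight $-G_\nu$, so it cancels. The surviving matchings have at most $|A|+|A'|$ edges. Therefore $\mathcal R_{\emptyset,\emptyset}=\widehat K_p'$ and $|\mathcal R_{A,A'}|\leq CL^{|A|+|A'|}$. Hence
\[
\|\widehat K_p-\widehat K_p'\|_\infty\leq C\sum_{j=1}^{2p}(\eta L^2)^{j/2}+C\nu^c\to0 .
\]

\noindent\emph{(ii) implies (iii).} Suppose that $\eta L^2\to\eta_*\in(0,\infty]$ along a subsequence. Then $\eps\leq e^{-L^4}$ eventually.

First let $\eta_*<\infty$. We evaluate all kernels with every argument at the origin. Since $F=1$ for a single point,
\[
\widehat K_2=\widehat K_2'+\big(F(0,0)^2-1\big)K_2'+o(1),\qquad K'_2=2\rn^2+O(L).
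\]
By \eqref{Imom},
\[
F(0,0)=1-g\nu\int_0^{t_0}(\hk_{2t}*v^\eps)(0)\,\mathrm dt+O(\eta^2)=1-\frac{g\eta}{2\pi}+O(\eta^2+\nu L^3).
\]
So $\widehat K_2-\widehat\gamma_2\to-g\eta_*/(2\pi^3)\neq0$ at the origin, and (ii) fails.

Now let $\eta_*=\infty$. Put $m=\widehat K_1(0,0)$, which is bounded by Theorem \ref{main}. For $|x-y|\leq\eps$ we have $G_\nu(x-y)=\rn+O(\nu^c)$. By \eqref{K1} and the gradient bound on $\gamma_1^\nu$, we also have $K_1(x,y)=\rn+m+O(\nu^c)$. Thus, for such $x,y$,
\[
K_2(x,y;x,y)=\widehat K_2(x,y;x,y)+2\rn^2+4\rn m+o(1).
\]
Moreover, $\alpha=2\lambda\rn+o(1/L)$ and $\theta=\lambda\rn^2+o(1)$. The inequality $\mathcal H(\Omega|\Omega^{(0)})\geq0$ now gives
\[
-\log\Z\geq\Tr\big((H-H^{(0)})\Omega\big)=\frac g2\iint v^\eps(x-y)\,\widehat K_2(x,y;x,y)+(g-\lambda)(\rn^2+2\rn m)+o(1).
\]
The left-hand side is bounded, by Theorem \ref{main}. By \eqref{lambdaA}, $g-\lambda\geq c\min(1,\eta)$, so the second term on the right tends to $+\infty$. Hence $\|\widehat K_2\|_\infty\to\infty$, and (ii) fails.
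\end{proof}

\end{document}
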